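# Linear-Time Comparison-Based Split-Findmin

Claude

*Autonomous unpublished manuscript*

## Abstract

A split-findmin structure tracks the smallest key in each part of a sequence while keys decrease and the parts are cut into smaller ones. It is a basic component of algorithms for shortest paths, weighted matching, and sensitivity analysis. For integer keys, m operations on n elements are known to take linear time. For keys that can only be compared, the best bound has been O(n + m log α(m,n)) for two decades, where α is the inverse-Ackermann function.

This paper gives a deterministic online structure that takes O(n + m) time, which is optimal. It uses linear space and touches keys only by copying and comparing them. The design joins the position-aware partial aggregates of finger B-tree aggregators with a new, lazy way to maintain subtree minima. We also obtain range-minimum queries with polylogarithmically many comparisons, and linear time per source for shortest paths in preprocessed real-weighted undirected graphs.

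## 1 Introduction

Many graph algorithms refine a partition of the vertices while lowering labels on them, and repeatedly need the smallest label in a part. When the parts are intervals of a fixed order, this task is called *split-findmin*. Gabow [6] introduced it in 1985 for weighted matching. It later became a standard component of hierarchy-based shortest-path algorithms [15, 18, 20].

Gabow's structure handles m operations on n elements in O((n+m) α(m,n)) time. Thorup [20] reached linear time for word-sized integer keys. For general keys, Pettie and Ramachandran [17, 18] reduced the bound to O(n + m log α(m,n)). As far as we know, this is still the best bound, even if one allows randomization and counts only comparisons. Superlinear split-findmin structures continue to appear in current work [8].

Whether the remaining factor can be removed is not clear from related problems. Verifying a minimum spanning tree takes linearly many comparisons offline [13], yet its online version has an inverse-Ackermann lower bound [16]. We show that online split-findmin has no such obstacle.

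Our structure, the *finger candidate tree* (FiCT), takes O(n+m) time in total and O(n) space. Decreasing a key and finding a minimum take O(1) time in the worst case, and the cost of splits is amortized (Theorem 3.4). FiCT is deterministic, so operations may depend on earlier answers.

The construction has three ingredients. The first is the central idea of FiBA, the sliding-window aggregator of Tangwongsan, Hirzel, and Schneider [19]. Aggregates on a spine accumulate *toward the finger* at its end, so a change low on the spine leaves everything higher intact. We use this to reduce all splits to O(n/2^h) requests for subtree minima at each height h, up to factors polynomial in h.

The second ingredient is new and exploits that slack. Because high nodes are consulted so rarely, a node of height h need not know its minimum. It suffices to keep O((h+1)^6) candidates, and we maintain all these candidate sets with seven amortized comparisons per update. The third ingredient is standard table lookup, which turns the comparison bound into a time bound.

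## 2 Problem Statement: Split-Findmin

We start with an example on six positions. Bars mark the cuts made so far.

| Operation | Keys | Interval minima |
|---|---|---|
| initially | 5 8 3 9 6 7 | 3 |
| cut after position 3 | 5 8 3 ∣ 9 6 7 | 3, 6 |
| lower position 4 to 2 | 5 8 3 ∣ **2** 6 7 | 3, 2 |
| lower position 6 to 4 | 5 8 3 ∣ 2 6 **4** | 3, 2 |
| cut after position 4 | 5 8 3 ∣ 2 ∣ 6 4 | 3, 2, 4 |

The key 4 changes no answer when it arrives, but a later cut exposes it. A structure must be ready for every such cut without knowing which will come.

**Definition 2.1.** The *split-findmin* abstract data type maintains keys k₁, …, kₙ from a totally ordered set and a partition of the positions 1, …, n into intervals. Initially there is one interval. The operations are:

- `decrease(i, k)` replaces kᵢ by min(kᵢ, k).
- `split(i)` cuts between positions i and i+1. It is called at most once for each i.
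- `findmin(i)` returns the smallest key in the interval containing i, a position holding that key, and the endpoints of the interval.

**Model.** Each operation must finish before the next is revealed. We use a random-access machine (RAM) with Θ(log n)-bit words. Keys are opaque, and copying or comparing them takes unit time.

**Lower Bounds.** Time Ω(n+m) is needed to read the input. Random access is necessary to match this, since on a pointer machine even identifying the intervals costs an inverse-Ackermann factor [14].

**Entries.** An *entry* is a pair (key, position), and entries are ordered lexicographically. Each initial key creates an entry, as does each `decrease` that strictly lowers a key. All entries are therefore distinct. The minimum of a range is the smallest entry ever created in it, so superseded entries are harmless.

With this vocabulary, our goal is

> to support any online sequence of m split-findmin operations deterministically in O(n+m) time.

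## 3 Finger Candidate Tree (FiCT)

Section 3.1 describes a logarithmic solution. Section 3.2 explains how to remove its bottlenecks, and Section 3.3 gives the algorithm and its guarantees. Until Theorem 3.4, we count only key comparisons and assume that n is a power of two.

### 3.1 Basic Algorithm: Augmented Binary Tree

Build a complete binary tree whose leaves are the positions. Let h(v) be the height of node v, with leaves at height 0. An entry is *under* v if its position is in the subtree of v, and min(v) is the smallest such entry (∞ if there is none). The *path* of an entry runs from its leaf to the root. For nodes, "below" means proper descendant.

The *pieces* of an interval are the maximal nodes contained in it. Pieces that are right children form its *left spine*, and pieces that are left children form its *right spine*. If the root is a piece, it counts as a left spine. As usual for dyadic decompositions, the left spine precedes the right spine. On each spine, heights strictly increase from the end of the interval inward. We call the lowest piece of a spine its *finger*.

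The basic algorithm stores min(v) at every node and also stores the minimum of every interval. A `decrease` repairs one path, and a `split` recombines the pieces of the two new intervals. Each costs O(log n).

### 3.2 Breaking the Inverse-Ackermann Barrier

There are two bottlenecks:

1. A split consults all pieces of an interval, even when it changes only low ones.
2. A decrease repairs all nodes on a path, although high nodes are seldom consulted.

**Constant-Cost Split.** Following FiBA, we give each piece P a position-aware aggregate:

> agg(P) is the smallest entry under P or under a taller piece of the same spine.

The minimum of an interval is the smaller of the aggregates at its fingers. When low pieces change, the aggregates of taller pieces remain valid.

For example, let n = 16. The interval [2,14] has left spine [2], [3,4], [5,8] and right spine [9,12], [13,14]. The five aggregates cover [2,8], [3,8], [5,8], [9,12], and [9,14]. After `split(3)`, only the pieces [2], [3], and [4] need new aggregates.

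In general, a split that acts at height g repairs O(g) aggregates, and only O(n/2^g) splits act at that height. We can thus afford any polynomial in h(v) to compute min(v).

**Constant-Cost Decrease.** Each node v stores a *threshold* θ(v), which is an entry or ∞, in place of its minimum. Initially all thresholds are ∞.

An entry is *fresh*, *spent*, or temporarily *waiting*. A fresh or spent entry has a *stop*, which is a node on its path or a symbol ⊤ above the root. The nodes of its path below the stop *see* the entry. No node sees a waiting entry. The candidates of v are the set F(v) of fresh entries it sees and the set S(v) of spent entries it sees.

Each node has a quota

$$q(v)=2\,(h(v)+1)\,(h(v)+2).$$

The sum of 1/q(v) along any path is less than 1/2. We use two conditions:

- Node v is *ripe* if |F(v)| ≥ q(v)(|S(v)|+1).
- Node w below x is *crowded for x* if |S(w) ∖ S(x)| ≥ q(w).

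A ripe node holds a tournament among its candidates. Fresh entries pay for it and become spent. They disappear from that node, but lower nodes still see them. The difficulty is to clear them from those nodes without paying again at every height. We do this in two ways.

The first way is *pulling*. Suppose a new entry e passes a node w that is crowded for x. We compare e with θ(x). If e is larger, it stops at x. Otherwise e beats every entry that w sees and x does not, and one comparison clears at least q(w) spent entries from w.

The second way is *recycling*. A tournament at x removes all of S(x) and reinserts those entries as fresh. This is affordable because a ripe node has far more fresh entries than spent ones.

The two rules complement each other. A fresh entry reaches x only if no lower node w on its path is crowded for x. So whenever a tournament at x gives w new spent entries, it also recycles all but fewer than q(w) of the old ones.

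The following *candidate invariants* make this precise.

- **I1.** For every node v, min(v) ≤ θ(v).
- **I2.** If entry e has stop x ≠ ⊤, then θ(x) ≤ e and min(x) < e.
- **I3.** A spent entry has a stop x ≠ ⊤, and θ(x) ≤ θ(w) for every node w that sees it.
- **I4.** If w is below x and both see a common fresh entry, then w is not crowded for x.
- **I5.** For every node v, |S(v)| < q(v)² + q(v).

### 3.3 Using Candidate Trees

Figure 1 shows how candidates are maintained. Within `add`, keys are compared only in Lines 8 and 21. Line 21 is a single knockout tournament on R ∪ W that follows the shape of the tree. It finds the smallest member under every node with |R ∪ W| − 1 comparisons. Line 19 shrinks sets S(·), so further nodes may become ripe during that loop.

```
 1 fun nodeMin(v)
 2   return the smallest entry of F(v) ∪ S(v)

 3 fun add(e)                          // e is new and waiting
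 4   climb(e); while some node is ripe: round()

 5 fun climb(e)
 6   for each node x on the path of e, from leaf to root
 7     if some w below x on this path is crowded for x
 8       if θ(x) < e
 9         make e fresh with stop x; return
10       while some w below x on this path is crowded for x
11         pull(w, x)
12   make e fresh with stop ⊤

13 fun pull(w, x)
14   θ(w) ← θ(x)
15   give stop w to every entry seen by w but not by x

16 fun round()
17   X ← ∅; W ← ∅
18   while some node v ∉ X is ripe
19     put v in X; put the entries of S(v) in W and make them waiting
20   R ← the union of F(v) over v ∈ X
21   for each v ∈ X: θ(v) ← the smallest entry of R ∪ W under v
22   for each v ∈ X: put the entry θ(v) in W and make it waiting
23   for each e ∈ R ∖ W
24     make e spent, with stop the lowest node of X on its path
25   for each e ∈ W: climb(e)
```
*Figure 1: Maintaining candidates.*

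Figure 2 builds split-findmin on top of these routines. To initialize, we call `add` on the n initial entries and set agg(root) to `nodeMin(root)`. Line 33 tests whether two references name the same entry, which needs no key comparison.

```
26 fun findmin(i)
27   return the smallest aggregate at a finger of i's interval

28 fun decrease(i, k)
29   if not k < k_i: return
30   k_i ← k; e ← (k, i); add(e); P ← the piece containing i
31   while P exists and e < agg(P)
32     old ← agg(P)
33     while P exists and agg(P) is old
34       agg(P) ← e; P ← the next lower piece of the same spine

35 fun split(i)
36   z ← the piece containing both i and i+1 if there is one,
         and otherwise their lowest common ancestor
37   record the cut
38   for each piece P of the two new intervals with h(P) < h(z),
         tallest first
39     agg(P) ← nodeMin(P)
40     if P has a next taller piece Q on its spine
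41       agg(P) ← min(agg(P), agg(Q))
```
*Figure 2: Split-findmin with position-aware aggregates.*

We now state the guarantees. Appendix A establishes the invariants, Appendix B proves the first three statements, and Appendix C proves the last.

**Lemma 3.1.** *Starting with no entries, any t calls to `add` terminate and make at most 7t comparisons. Between calls, every node v sees min(v), if it is finite, and sees fewer than q(v)(q(v)+1)² = O((h(v)+1)⁶) entries.*

**Theorem 3.2.** *In FiCT, `findmin(i)` returns the smallest entry of the interval containing i.*

**Theorem 3.3.** *Initialization, m₁ decreases, m₂ findmins, and any number of splits together make at most 11m₁ + m₂ + O(n) comparisons.*

**Theorem 3.4.** *For every n, split-findmin has a deterministic online RAM implementation with O(n) space that performs initialization and any m operations in O(n+m) time. Each `decrease` and each `findmin` takes O(1) time in the worst case.*

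## 4 Range Queries

The candidate sets do not depend on the cuts. One tree can therefore serve queries on arbitrary, overlapping ranges. The bounds in this section concern comparisons only.

**Theorem 4.1.** *After O(n) initial comparisons, an array can be maintained with 8 amortized comparisons per `decrease` so that the minimum of any range of length ℓ is found with O(log⁷(ℓ+1)) comparisons in the worst case.*

*Proof.* Pad the array to a power of two. A decrease costs the test in Line 29 and at most one `add`. A range of length ℓ has O(log(ℓ+1)) pieces, each of height at most log₂ ℓ. Call `nodeMin` on each and apply Lemma 3.1. ∎

## 5 Applications

**Shortest Paths.** Pettie and Ramachandran [18, Theorem 1.1] prove the following in the comparison-addition model. A connected undirected graph with n vertices, m edges, and nonnegative real lengths can be preprocessed in O(m + n log n) time into a structure of size O(n). Afterwards, shortest paths from any source take time proportional to the complexity of split-findmin with O(m) operations on n elements. This gave O(m log α(m,n)) per source. Substituting Theorem 3.4 yields the following.

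**Corollary 5.1.** *After O(m + n log n) deterministic preprocessing of such a graph, shortest paths from any source take O(m) time. Hence s sources take O(sm + n log n) time.*

For all n sources in sparse graphs, Kawarabayashi and Kohara [12] already achieve the optimal O(n²). The corollary gives linear time per source as soon as s ≥ log n.

**Sensitivity Analysis.** Pettie [17] reduces sensitivity analysis of minimum spanning trees and shortest-path trees to O(m) split-findmin operations and linear additional work. Both thus take deterministic linear time. We do not claim priority for this consequence. Pettie also reduces these offline problems to computing a minimum spanning tree, for which a deterministic linear-time algorithm was announced in 2026 (see the references in [8]).

## 6 Related Work

**Split-Findmin.** Gabow [6] and Pettie [17] divide each interval into blocks whose sizes rise and then fall, as our pieces do. They keep exact minima at O(α) nested levels. Pettie's improvement locates the affected levels by binary search, which accounts for the factor log α. In contrast, FiCT does not determine for each new key the levels at which it is the minimum. Thorup's linear bound [20] uses atomic heaps and depends on the binary representation of the keys.

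**Offline Problems.** Goddard et al. [9] find the maxima of a known set system with an optimal expected number of comparisons. Dixon, Rauch, and Tarjan [4] perform sensitivity analysis in expected linear time. Such algorithms see all sets and keys at the outset, whereas FiCT must answer before later keys and cuts are chosen. For arbitrary semigroups, even offline interval sums need an inverse-Ackermann factor [3]. FiCT lies outside that model because it branches on comparisons.

Filtering items against earlier minima is familiar from [9]. Setting aside a constant fraction of the items for reprocessing is familiar from Chazelle's spanning-tree algorithm [2]. We believe that their online combination through I4 is new.

**Fingers and Aggregates.** Finger trees go back to Guibas et al. [10]. Our spine aggregates are the left and right aggregates of FiBA [19], specialized to the minimum and applied to each interval. FiBA keeps exact subtree aggregates off the spines and pays O(log d) for a change at distance d from the nearer end. Candidate sets remove that cost for decreases. Lines 31–34 are the usual amortized update of suffix minima, which Haeupler et al. [11] use in working-set heaps.

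**Table Lookup.** Appendix C follows the microset method of Gabow and Tarjan [7]. Similar blocking and precomputation appear in [1, 4, 17, 20].

## 7 Conclusion

Comparison-based split-findmin takes Θ(n+m) time, deterministically and online. Position-aware aggregates make queries to high nodes rare enough that short candidate lists can replace exact minima, and these lists cost a constant number of comparisons per update. The result is asymptotic: the constants in the O(n) term and in the tables are large, and we report no experiments. We leave open whether splits can also take worst-case constant time, and whether Theorem 4.1 holds for running time.

## References

1. M. Bender and M. Farach-Colton. The LCA problem revisited. LATIN, 2000.
2. B. Chazelle. A minimum spanning tree algorithm with inverse-Ackermann type complexity. J. ACM, 2000.
3. B. Chazelle and B. Rosenberg. The complexity of computing partial sums off-line. Int. J. Comput. Geom. Appl., 1991.
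4. B. Dixon, M. Rauch, and R. Tarjan. Verification and sensitivity analysis of minimum spanning trees in linear time. SIAM J. Comput., 1992.
5. M. Fredman and R. Tarjan. Fibonacci heaps and their uses in improved network optimization algorithms. J. ACM, 1987.
6. H. Gabow. A scaling algorithm for weighted matching on general graphs. FOCS, 1985.
7. H. Gabow and R. Tarjan. A linear-time algorithm for a special case of disjoint set union. JCSS, 1985.
8. I. Gholami and M. Hajiaghayi. Linear minimum cut and near-linear single-source shortest paths. arXiv:2611.34911, 2026.
9. W. Goddard, C. Kenyon, V. King, and L. Schulman. Optimal randomized algorithms for local sorting and set-maxima. SIAM J. Comput., 1993.
10. L. Guibas, E. McCreight, M. Plass, and J. Roberts. A new representation for linear lists. STOC, 1977.
11. B. Haeupler, R. Hladík, V. Rozhoň, R. Tarjan, and J. Tětek. Universal optimality of Dijkstra via beyond-worst-case heaps. FOCS, 2024.
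12. K. Kawarabayashi and Y. Kohara. Report-and-Run: A simple optimal algorithm for all-pairs shortest paths in sparse graphs. arXiv:2612.03886, 2026.
13. J. Komlós. Linear verification for spanning trees. Combinatorica, 1985.
14. H. La Poutré. Lower bounds for the union-find and the split-find problem on pointer machines. JCSS, 1996.
15. J. Orlin and L. Végh. Directed shortest paths via approximate cost balancing. arXiv:2007.07975, 2020.
16. S. Pettie. An inverse-Ackermann type lower bound for online minimum spanning tree verification. Combinatorica, 2006.
17. S. Pettie. Sensitivity analysis of minimum spanning trees in sub-inverse-Ackermann time. ISAAC, 2005; arXiv:1407.1910.
18. S. Pettie and V. Ramachandran. A shortest path algorithm for real-weighted undirected graphs. SIAM J. Comput., 2005.
19. K. Tangwongsan, M. Hirzel, and S. Schneider. Sub-O(log n) out-of-order sliding-window aggregation. arXiv:1810.11308, 2018.
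20. M. Thorup. Undirected single-source shortest paths with positive integer weights in linear time. J. ACM, 1999.

## A Candidate Invariants

We show that Figure 1 maintains I1–I5. They hold when there are no entries. Creating a waiting entry can only lower values min(v), which preserves them. Throughout, min(v) includes waiting entries.

The nodes that see an entry form an initial segment of its path. Hence, if a, b, x occur in this order going up a path, possibly with repetition, then

$$S(a)\setminus S(b)\ \subseteq\ S(a)\setminus S(x). \tag{1}$$

**Lemma A.1.** *If I2 holds and no entry is waiting, then v sees min(v) whenever it is finite.*

*Proof.* Otherwise e = min(v) has a stop x at or below v. Then I2 gives min(v) ≤ min(x) < e, a contradiction. ∎

**Lemma A.2.** *Suppose I1–I5 hold, e is waiting, and w is below x on the path of e. Suppose also that e ≤ θ(x), and that θ(x) ≤ θ(y) for every node y from w to x. Then `pull(w,x)` preserves I1–I5, enlarges no set S(·), and leaves S(x) unchanged.*

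*Proof.* Call the entries changed in Line 15 *moved*. Their stops are lowered, and x saw none of them. This gives the last two claims and I5. Invariant I1 holds because min(w) ≤ e ≤ θ(x).

*I2.* The threshold θ(w) does not increase, so only moved entries need checking. A moved entry f had a stop y above w and at or below x. Thus e ≤ θ(x) ≤ θ(y) ≤ f. Since f is not waiting, f ≠ e, and so min(w) ≤ e < f.

*I3.* There are three kinds of affected spent entries.

- An entry that already had stop w is safe because θ(w) does not increase.
- For a moved entry with old stop y, each node a that still sees it has θ(a) ≥ θ(y) ≥ θ(x), and θ(x) is the new θ(w).
- An entry still seen by w is also seen by x. The threshold of its stop is therefore at most θ(x), the new θ(w).

*I4.* Let a be below b, and suppose both see a fresh entry u after the call. They also saw u before it. If S(a) ∖ S(b) gains no member, we are done.

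Otherwise it gains a moved entry f that a still sees and that b has ceased to see. Then a is below w, and w is at or below b. Moreover b is below x, since b saw f and x did not. As w lies between a and b, it sees u after the call. So u was not moved, which means that x sees u. By I4 before the call, |S(a) ∖ S(x)| < q(a). This set has not grown, and by (1) it contains the new S(a) ∖ S(b). ∎

**Lemma A.3.** *A call `climb(e)` terminates and preserves I1–I5.*

*Proof.* A call `pull(w,x)` empties S(w) ∖ S(x) and makes no node newly crowded for x. So the loop in Line 10 terminates. Each iteration of Line 6 that does not return ends with no node of the path crowded for x.

We check the hypotheses of Lemma A.2. The iteration for the leaf does nothing. Consider a later iteration x, and let x′ be the preceding node. Any w pulled in this iteration was crowded for x at its start. At that time |S(w) ∖ S(x′)| < q(w), either by the preceding iteration or because w = x′.

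Hence some spent entry was seen by w and x′ but not by x, so its stop was x. By I3, θ(x) ≤ θ(y) for all y from w to x. Earlier pulls in this iteration only assign the value θ(x), so they preserve these inequalities. Finally, e ≤ θ(x) because the test in Line 8 failed.

It remains to check the placement of e. In Line 9 we have min(x) ≤ θ(x) < e, which is I2. In both Line 9 and Line 12, no node of the path is crowded for the highest node that sees e. By (1), I4 holds for all pairs of nodes that see e. ∎

**Lemma A.4.** *If I1–I5 hold and no entry is waiting, the same is true after `round()`.*

*Proof.* By Lemma A.3, it suffices to establish the invariants just before Line 25.

Let v ∈ X. Every entry that v saw at the start of the round belongs to R ∪ W in Line 21. By Lemma A.1, that line sets θ(v) = min(v). Thus I1 holds and no threshold increases. After Line 24, nodes of X see no entries. We call the entries of R ∖ W *newly spent*.

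*I2.* Entries with unchanged stops are safe because thresholds do not increase. A newly spent entry e has a stop x ∈ X. Line 22 put min(x) in W, so θ(x) = min(x) < e.

*I3.* If a newly spent entry has stop x and is seen by w, then θ(x) = min(x) ≤ min(w) ≤ θ(w). Any other spent entry is seen only by nodes outside X, whose thresholds are unchanged. The threshold of its stop has not increased.

*I4.* Let a be below b, and suppose both see an entry that is still fresh. Every node from a to b sees that entry, so none of them is in X. A newly spent entry seen by a has its stop in X, hence above b, and so belongs to S(b). Entries made waiting leave S(a) and S(b) together. Therefore S(a) ∖ S(b) gains no member.

*I5.* Only a node w that sees a newly spent entry e needs checking. Then w ∉ X, and the stop x of e is above w. At the start of the round, e was fresh and seen by some node of X. It was therefore seen by x, the lowest node of X on its path, and also by w. By I4, |S(w) ∖ S(x)| ≤ q(w) − 1 at that time.

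Lines 18–19 made all of S(x) waiting, so |S(w)| ≤ q(w) − 1 when that loop ended. Since w was not ripe then, |F(w)| < q(w)². Every newly spent entry seen by w comes from this set F(w), because Line 24 only lowers stops. Hence |S(w)| < q(w) + q(w)² afterwards. ∎

## B FiCT Correctness & Complexity

*Proof of Lemma 3.1.* One coin pays for one comparison. We maintain the following reserve on each entry:

$$
\mathit{coins}(e)=
\begin{cases}
6 & \text{if } e \text{ is fresh},\\
\sum_{v\text{ sees }e} 1/q(v) & \text{if } e \text{ is spent},\\
0 & \text{if } e \text{ is waiting}.
\end{cases}
$$

A spent entry holds less than half a coin.

Seven coins suffice for a `climb`. Six go to the climbing entry, and one pays for the comparison that stops it, if there is one. Every other comparison is followed by a pull. That pull removes at least q(w) entries from some S(w) and so releases at least one coin. No pull increases any reserve.

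A `round` pays for itself. When v joins X it is ripe, so |S(v)| + 1 ≤ |F(v)|/q(v). The left side bounds the contribution of v to W in Lines 19 and 22. The sets F(v) do not change in Lines 18–20. For those sets,

$$
|W|\ \le\ \sum_{v\in X}\frac{|F(v)|}{q(v)}
\ \le\ \sum_{e\in R}\ \sum_{v\text{ on the path of }e}\frac1{q(v)}
\ \le\ \frac{|R|}{2}.
$$

All entries of R cease to be fresh, which releases 6|R| coins. The round needs at most

- |R| + |W| ≤ 3|R|/2 coins for the tournament,
- |R|/2 coins for the newly spent entries, and
- 7|W| ≤ 7|R|/2 coins for the climbs.

These sum to 11|R|/2. A ripe node sees at least four fresh entries, so each round lowers the total reserve by at least |R|/2 ≥ 2. The reserve is nonnegative, and hence the loop in Line 4 terminates. Only the first `climb` of each `add` is billed from outside, which gives the bound 7t.

When `add` returns, the invariants hold and no entry is waiting. By Lemma A.1, v sees min(v). Write q = q(v). By I5, |S(v)| + 1 ≤ q² + q. Since v is not ripe, |F(v)| < q(q² + q). Together these give |F(v)| + |S(v)| < q(q+1)². ∎

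*Proof of Theorem 3.2.* By Lemma 3.1, `nodeMin` is correct. It suffices to show that every aggregate has its defined value, since the finger aggregates together cover the interval.

A decrease affects only the piece containing the position and the lower pieces of its spine. Aggregates are nonincreasing toward the finger. So Lines 31–34 replace exactly those affected aggregates that exceed e.

Consider a split, and let g = h(z). Any new pieces are below z. A piece Q of a new interval with h(Q) ≥ g is therefore an old piece. Its aggregate covered a contiguous range, tiled by Q and the taller pieces of its spine. We claim that the cut does not divide this range.

- The cut is not inside Q, which is still a piece.
- If it were inside one of the taller pieces, that piece would be z and would have height above g.
- If it were between two of these pieces, z would be a proper ancestor of both and would again have height above g.

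Hence agg(Q) remains correct. Lines 38–41 recompute all other aggregates of the two intervals from their definition. ∎

*Proof of Theorem 3.3.* Initialization costs O(n) by Lemma 3.1, and a `findmin` costs at most one comparison. For the spines, keep one coin on each piece whose aggregate lies under that piece itself. This is one coin per distinct aggregate value on a spine.

A decrease is billed 1 for Line 29 and 7 for `add`. Suppose Line 31 succeeds t ≥ 1 times. Each success after the first eliminates a distinct aggregate value, and only the value e is added. The amortized cost of the loop is thus at most (t+1) − (t−1) + 1 = 3. If t = 0, it is 1. The total is at most 11.

A split with h(z) = g repairs at most 4g aggregates, because each of the four spines has at most one piece per height. Including new coins, it costs O(g⁷) by Lemma 3.1.

A node serves as z at most twice. It serves at most once as a piece, since afterwards it contains a cut. It serves at most once as a lowest common ancestor, since it has that role for only one pair of adjacent leaves. There are n/2^g nodes of height g, so all splits cost

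$$\sum_{g\ge1} 2\cdot\frac{n}{2^g}\cdot O(g^7)=O(n). \qquad ∎$$

## C Running Time on a RAM

We run FiCT by table lookup on very small blocks and connect the blocks with a simple structure. In the three lemmas below, m counts the operations on the structure in question. Each structure uses space linear in its number of positions and answers `findmin` in O(1) worst-case time. We assume that n exceeds a suitable constant, since smaller instances can be handled by scanning.

**Lemma C.1.** *Let b = O((log log n)²) be a power of two. After O(n) preprocessing time and space shared by all instances, split-findmin on b positions takes O(b+m) time.*

*Proof.* Resolve every choice in Figures 1 and 2 by a fixed rule that does not inspect keys. Between operations, the algorithm needs only the entries that are seen by their leaves or serve as thresholds or aggregates. These include the current entry of each position. Each leaf sees O(1) entries by Lemma 3.1, so O(b) entries are needed in all. An operation creates at most one more. Store their keys in O(b) slots, releasing unneeded slots at the end of each operation.

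A *configuration* records everything except the key values:

- the cuts;
- the position, status, and stop of each slot's entry;
- the slots of all thresholds, aggregates, and current keys;
- the program counter and local variables, including X, R, W, and the tournament winners.

This takes O(b log b) = o(log n) bits and fits in one word.

A configuration determines the computation up to the next key comparison or the end of the operation. This stretch takes b^{O(1)} steps, because a single climb or round takes b^{O(1)} steps and every round makes a comparison.

Simulate that many steps from every bit string of the configuration length, ignoring invalid ones. Tabulate either the two slots to compare and the successor configuration for each outcome, or the final configuration, the output, and a free slot. Building the table takes 2^{O(b log b)} = O(n) time and space.

An operation writes its name and position into the configuration, writes its key (if any) into the free slot, and follows the table. It takes O(1) time plus O(1) per comparison. Theorem 3.3 completes the proof. ∎

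**Lemma C.2.** *Split-findmin on k positions takes O(k log²(k+1) + m) time.*

*Proof.* A Fibonacci heap [5] supports insertion and decrease in O(1) amortized time, deletion in logarithmic amortized time, and reading the minimum in O(1) worst-case time. Give each interval a record with its endpoints and such a heap. Each position points to its record.

A split moves the positions of the smaller side to a new record and heap. Each position moves at most log₂ k times, at amortized cost O(log(k+1)) per move. ∎

**Lemma C.3.** *Suppose split-findmin on b positions takes O(b+m) time, and log₂² k ≤ b ≤ k. Then split-findmin on k positions takes O(k+m) time.*

*Proof.* Pad k to a multiple of b with copies of the last key, and cut off the padding after initialization. Give each block of b consecutive positions an *inner* structure. Keep one *outer* structure from Lemma C.2, whose positions are the blocks and whose keys are their smallest entries. Its cost is O((k/b) log²(k+1) + m) = O(k+m). Record all cuts in a bit array.

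A decrease is passed to one inner structure and to the outer structure. A call `split(i)` *marks* the block containing i. It also splits that block's inner structure, unless i is the block's last position. When a block is first marked, at most two outer splits isolate it.

Call a maximal run of unmarked blocks, or an inner interval of a marked block, a *segment*. One inner or outer `findmin` returns the endpoints and the minimum of the segment containing a given position.

Every marked block has a cut after one of its positions, so no interval extends beyond a marked block on both sides. Each interval therefore consists of at most three consecutive segments. To answer `findmin(i)`, start with the segment containing i and extend in both directions until a cut or an end of the array is reached. This takes O(1) calls. ∎

*Proof of Theorem 3.4.* Let b₁ be the smallest power of two that is at least log₂² n. Let b₂ be the smallest power of two that is at least log₂² b₁. Lemma C.1 handles b₂ positions. Applying Lemma C.3 twice handles b₁ positions and then n positions. The result is a structure D with O(n) space, O(n+m) total time, and O(1) worst-case time for `findmin`.

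To make `decrease` worst-case constant as well, we buffer it. Outside D, keep the current keys, a duplicate-free list of changed positions, and the minimum of each interval, stored at its left endpoint. D reports that endpoint in O(1) time. A `decrease` updates only this outside information, and a `findmin` reads it.

A `split` first passes the listed changes to D and empties the list. It then splits D and stores the two new minima. Each change passed to D is charged to a distinct earlier `decrease`, so the total time remains O(n+m). ∎
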